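\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\ex}{\mathbf e}
\title{Very Ample Polarisation Types on Abelian Varieties of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\footnotetext{Mathematics Subject Classification: 14K25, 14C20, 14E25.}

\begin{abstract}
For $g\geq 500$ we determine the types $(d_1,\dots,d_g)$ for which a generic polarisation is very ample. They are the types with at least $g+1$ odd theta functions, other than $(1,\dots,1,2,\dots,2,4)$. For every type in these dimensions, we also compute the dimensions of the double point locus and of the ramification.
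\end{abstract}

\section{Introduction}

Consider a polarised complex abelian variety $(A,L)$ of type $\delta=(d_1,\dots,d_g)$, and put $d=d_1\cdots d_g=h^0(L)$. For which $\delta$ is $L$ very ample when $(A,L)$ is generic? If $d_1\geq2$, the theorems of Lefschetz and Ohbuchi \cite{O} give the answer, and Ramanan \cite{R} settled the case of surfaces. If $d_1=1$ and $g$ is arbitrary, the best general sufficient conditions we know of are exponential in $g$. They are due to Debarre, Hulek and Spandaw \cite{DHS} and to Ito \cite{It}, respectively.

\begin{thm}\label{known}
For generic $(A,L)$, the bundle $L$ is very ample in each of the following cases:

a) $\delta=(1,\dots,1,d)$ and $d>2^g$;

b) $\delta$ is arbitrary and $d>2^{2g-1}$.
\end{thm}

For $\delta=(1,\dots,1,d)$ and $d>g>2$, Conjecture 4 of \cite{DHS} predicts that the generic map $\phi_L$ ramifies in dimension $2g-d$ and is an embedding off a set of dimension $2g+1-d$. Iyer \cite{Iy} found that this fails at $d=2g+2$.

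\begin{thm}\label{iyer}
For $g\geq3$, a very ample line bundle of type $(1,\dots,1,d)$ has $d\geq 2g+3$.
\end{thm}

Let $s$ be the number of even $d_i$, and let
$$h=\frac{d-2^s}{2}.$$
This is the number of odd theta functions. Call $\delta$ \emph{exceptional} if it has the form $(1,\dots,1,2,\dots,2,4)$, with at least one $1$ and any number of $2$'s, possibly none. We first extend \ref{iyer} to all types.

\begin{thm}\label{nec}
Let $g\geq3$. If $h\leq g$, or if $\delta$ is exceptional, then no line bundle of type $\delta$ is very ample.
\end{thm}

Our main result is that in large dimension there is no other obstruction.

\begin{thm}\label{main}
Let $g\geq500$ and let $(A,L)$ be generic of type $\delta$. Then $L$ is very ample if and only if $h\geq g+1$ and $\delta$ is not exceptional.
\end{thm}

We prove a more precise statement. Let $D$ be the set of pairs $(x,y)$ of distinct points of $A$ which fail to impose independent conditions on $|L|$. Let $R\subset A\times\p^{g-1}$ be the set of tangent directions, viewed as subschemes of length two, which fail to do so. Thus $L$ is very ample exactly when $D$ and $R$ are empty. Negative dimension will mean that a set is empty.

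\begin{thm}\label{dim}
Let $g\geq500$, let $(A,L)$ be generic of type $\delta$, and put
$$\kappa=\max(2g+1-d,\ g-h).$$
Then $\dim R=\kappa-1$. Moreover $\dim D=\kappa$, unless $\delta$ is exceptional and $\kappa<0$, in which case $D$ is finite and non-empty.
\end{thm}

Since $\kappa<0$ is equivalent to $h\geq g+1$, this contains \ref{main}. It also shows, for $g\geq 500$, that the generic $\phi_L$ is an immersion exactly when $h\geq g$. Together with the lower bounds of \cite[Theorem 1]{DHS}, it proves Conjecture 4 of \cite{DHS} for $g\geq500$ and all $d\neq2g+2$. In Iyer's case $d=2g+2$, the generic $\phi_L$ is an immersion which identifies finitely many pairs of points.

By \ref{known} b) and \ref{nec}, the criterion of \ref{main} is valid for all but finitely many types, counting all dimensions together. We expect it to hold for every $g\geq3$, but we do not prove this.

The proof of \ref{dim} uses a degeneration of theta functions, as in \cite{DHS}. However, we do not embed the degenerate variety. In Section 3 we show that a family of double points would have to meet the locus of products $A_1\times B$, with $B$ simple and with the coordinates in $A_1$ prescribed at will. It is therefore enough to bound the local dimension at such points, which is done in Sections 4 and 5.

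\section{Proof of \ref{nec}.}

Write $\ex(t)=\exp(2\pi it)$ and $\tau[\nu]={}^t\nu\tau\nu$. Put $\Lambda=\bigoplus d_i\Z$ and $G=\Z^g/\Lambda$. For $\tau$ in the Siegel space $\HH_g$ and $j\in\Q^g/\Lambda$, let
$$A_\tau=\C^g/(\Z^g+\tau\Lambda),\qquad
\theta_j(z)=\sum_{\nu\in j}\ex(\tau[\nu]/2+\nu\cdot z).$$
For $l\in\Q^g$ we have
\begin{equation}\label{shift}
\theta_j(z+\tau l)=\ex(-\tau[l]/2-l\cdot z)\,\theta_{j+l}(z),\qquad \theta_j(-z)=\theta_{-j}(z).
\end{equation}
The $\theta_j$ with $j\in G$ form a basis of the sections of a line bundle $L_\tau$ of type $\delta$. After translating $L$, we may assume $(A,L)=(A_\tau,L_\tau)$ (see \cite{BL}). Since $G$ has $2^s$ elements killed by $2$, the odd sections form a space of dimension $h$.

Call a $2$-torsion point $x=(l'+\tau l)/2$, with $l'\in\Z^g$ and $l\in\Lambda$, even or odd according to the parity of $l\cdot l'$. There are $2^{2g-1}+2^{g+s-1}$ even points. If $f$ is an even section, (\ref{shift}) shows that the function $z\mapsto\ex(l\cdot z/2)f(x+z)$ has the parity of $x$. So the even sections vanish at the odd points. At an even point their differentials vanish, in a suitable local trivialisation.

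The first two cases below follow the argument of \cite{Iy}, where the transversality step is credited to M.~Gross.

\medskip\noindent{\bf Case 1:} $h<g$.

The sections span at most $h+1\leq g$ independent $1$-jets at $0$, so $L$ is not very ample.

\medskip\noindent{\bf Case 2:} $h=g$.

Suppose $L$ is very ample, and let $Z$ be the zero scheme of the odd sections. If $x\in Z$ then $\phi_L(x)=\phi_L(-x)$, so $2x=0$. The point $x$ is even, since it is not a base point. As $\phi_L$ is an immersion at $x$, the differentials of the odd sections span the cotangent space there. So $Z$ is finite and reduced. It has $L^g=g!\,d$ points, whence
$$g!\,(2g+2^s)\leq 2^{2g-1}+2^{g-1}2^s.$$
But $2g\cdot g!>2^{2g-1}$ and $g!>2^{g-1}$ for $g\geq3$.

\medskip\noindent{\bf Case 3:} $\delta$ is exceptional.

Let $e_1,\dots,e_g$ be the standard basis. Since $d_1=1$, the point $x=(e_1+\tau e_1)/2$ is an odd $2$-torsion point. If the last coordinate of $j\in G$ is even, then $2j=0$, so $\theta_j$ is even and $\theta_j(x)=0$. Translation by $e_g/2$ fixes these $\theta_j$ and changes the sign of all the others. Hence $(x,x+e_g/2)\in D$. \qed

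\section{Subvarieties of the universal family}

Let $\Gamma$ be a principal congruence subgroup, of sufficiently divisible level, in the automorphism group of the polarised period lattice. It is a torsion-free subgroup of finite index in $Sp_{2g}(\Z)$. The pairs $(A_\tau,L_\tau)$ form an algebraic family $\cA$ over $S=\Gamma\backslash\HH_g$. Let $\mathcal P\to S$ be the bundle of lines in the Lie algebra of $\cA$.

Take $\rho\in\{0,1,2\}$ and $\sigma\in\{0,1\}$ with $1\leq\rho+\sigma\leq2$, and form the fibre product
$$\pi:\cX=\cA^\rho\times_S\mathcal P^\sigma\longrightarrow S.$$
Its universal cover is $\HH_g\times(\C^g)^\rho\times(\p^{g-1})^\sigma$, with coordinates $(\tau,t,u)$, where $t=(t^a)_{1\leq a\leq\rho}$. We omit $t$ if $\rho=0$, and $u$ if $\sigma=0$. Call an irreducible closed subvariety $W\subset\cX$ \emph{free} if it dominates $S$ and no non-trivial integer combination of the $t^a$ vanishes identically on $W$.

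We allow any rational change of coordinates $z\mapsto{}^tEz$, $\tau\mapsto{}^tE\tau E$, with $E\in GL_g(\Q)$. In the new coordinates, given $g=m+n$, write
$$\tau=\begin{pmatrix}\tau_1&{}^tb\\ b&\tau_2\end{pmatrix},\qquad t=(t_1,t_2),\qquad u=(u_1,u_2),$$
where the subscript $1$ refers to the first $m$ coordinates. Put $B_{\tau_2}=\C^n/(\Z^n+\tau_2\Z^n)$.

\begin{pro}\label{meet}
Let $W\subset\cX$ be free. Let $m\geq1$ and $k=(\rho+\sigma)m$, and assume $2k<n$. Then there is a compact set $\mathcal K$ of triples $(\tau_2,t_2,u_2)$, all with $B_{\tau_2}$ simple, which has the following property. For every $(\tau_1,t_1)$, the inverse image of $W$ in the universal cover contains a point with these coordinates and with
$$b=0,\qquad u_1=0,\qquad(\tau_2,t_2,u_2)\in\mathcal K.$$
\end{pro}

The proof uses three known results.

\smallskip
(I) (Borel \cite{Bo}, in the range given by Tshishiku \cite[Theorem 2]{T}.) Let $g\geq 3$, let $\Gamma$ have finite index in $Sp_{2g}(\Z)$, and let $U$ be an algebraic representation of $Sp_{2g}(\R)$. In degrees less than $g$, we have $H^*(\Gamma,U)=\R[\lambda_1,\lambda_3,\dots]\otimes U^{Sp}$. Here the $\lambda_i$ are the Chern classes of the Hodge bundle.

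\smallskip
(II) (Gao \cite[Theorem 1.1(i)]{G}.) Consider a section of an abelian scheme which lies in no torsion translate of a proper abelian subscheme. Its Betti map is given by its real coordinates in a local basis of periods. If this map is nowhere a submersion, then there is a quotient abelian scheme, of some relative dimension $l$, such that the image of the section in the universal abelian variety of relative dimension $l$ has dimension less than $l$. Finite coverings of the base are allowed throughout.

\smallskip
(III) (Darroch \cite{Da}.) If a sum of independent $\{0,1\}$-valued random variables has integer mean, then this mean is its most probable value.

\smallskip
For $m=1$, the form in the next lemma is, up to a factor, the nef class studied by Debarre, Ein, Lazarsfeld and Voisin \cite{DELV}.

\begin{lemma}\label{pos}
Let $\omega_{11}$, $\omega_{12}=\omega_{21}$, $\omega_{22}$ be real $(1,1)$-forms on a complex vector space of dimension $2m$, with $\sum c_ac_{a'}\omega_{aa'}\geq0$ for all $c\in\R^2$. Put $\Delta=\omega_{11}\omega_{22}-\omega_{12}^2$. Then $\Delta^m\geq0$.
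\end{lemma}

\begin{proof}
By continuity, we may assume that the given forms are positive definite for $c\neq0$. For a symmetric $2\times2$ matrix $M$, put $\omega_M=\sum M_{aa'}\omega_{aa'}$. The volume $\omega_M^{2m}$ is a proper function on the positive definite $M$ of determinant $1$. As $SL_2(\R)$ preserves $\Delta$, we may assume that its minimum is at the identity $I$.

Let $M_\psi=\left(\begin{smallmatrix}\cos\psi&\sin\psi\\ \sin\psi&-\cos\psi\end{smallmatrix}\right)$, and let $\mu_1,\dots,\mu_{2m}$ be the eigenvalues of $\omega_{M_\psi}$ with respect to $\omega_I$. They lie in $[-1,1]$ because $I\pm M_\psi\geq0$. Their sum is $0$ by minimality. The mean of the $2m$-th power of a linear form over the unit sphere of $\R^3$ gives
$$\frac{(4\Delta)^m}{2m+1}=\frac1{4\pi}\int_0^{2\pi}\!\!\int_0^\pi(\omega_I\cos t+i\,\omega_{M_\psi}\sin t)^{2m}\sin t\,dt\,d\psi .$$
The power under the integral is $\omega_I^{2m}$ times
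$$\prod_q\Big(\frac{1+\mu_q}2e^{it}+\frac{1-\mu_q}2e^{-it}\Big)=\sum_{l=-m}^m a_le^{2ilt}.$$
By (III), $0\leq a_l\leq a_0$. So the inner integral, divided by $\omega_I^{2m}$, is
$$\sum_l\frac{2a_l}{1-4l^2}\ \geq\ 2a_0\Big(1-2\sum_{l=1}^m\frac1{4l^2-1}\Big)=\frac{2a_0}{2m+1}>0.\qedhere$$
\end{proof}

\begin{proof}[Proof of \ref{meet}]
The integer relations define countably many proper closed subsets of each component of the geometric generic fibre of $W$. Choose a point outside them and replace $W$ by its closure. We may thus assume that $W$ is generically finite over $S$.

\medskip\noindent{\bf Step 1:} A positive form on $W$.

Write $t^a=p^a+\tau q^a$ with $p^a,q^a\in\R^g$. The Betti forms
$$\omega_{aa'}=\tfrac12\sum_i(dp^a_i\wedge dq^{a'}_i+dp^{a'}_i\wedge dq^a_i)$$
are closed and descend to $\cX$. The $\C^g$-valued forms $\varphi_a=dp^a+\tau\,dq^a=dt^a-d\tau\,q^a$ have type $(1,0)$. For real $c_a$ and $\varphi=\sum c_a\varphi_a$, we have
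$$\sum c_ac_{a'}\omega_{aa'}=\tfrac i2\,{}^t\varphi\,({\rm Im}\,\tau)^{-1}\wedge\bar\varphi\ \geq0.$$
The geometric generic fibre of $\cA$ has endomorphism ring $\Z$. So every non-zero quotient of $\cA^\rho$ is isogenous to a power of $\cA$, and has $g(g+1)/2\geq2g$ moduli. By (II), there is an open set of points of $W$ at which $(\varphi_a)$ maps the tangent space onto $(\C^g)^\rho$.

If $\sigma=1$, let $\xi=\frac i{2\pi}\partial\bar\partial\log({}^t\bar u\,({\rm Im}\,\tau)^{-1}u)$. This form represents $c_1(\mathcal O_{\mathcal P}(1))$. At $\tau=iI$, $u=(1,0,\dots,0)$, the Levi form of the logarithm is
$$\sum_{l\geq2}|\dot u_l-\dot\tau_{l1}/2i|^2+\tfrac14\sum_{l\geq1}|\dot\tau_{l1}|^2 .$$
By homogeneity, $\xi$ is semipositive everywhere. It has rank at least $g$ on $W$ wherever $W\to S$ is \'etale.

Put $\Phi=1$, $\omega_{11}^m$ or $\Delta^m$ according as $\rho=0$, $1$ or $2$, and let $\Psi=\Phi\wedge\xi^{\sigma m}$. This is a closed $(k,k)$-form. It is non-negative on every complex tangent $k$-plane; for $\rho=2$ this is \ref{pos}. It is positive on some $k$-plane tangent to $W$, at a point where $W\to S$ is \'etale. Indeed, if $\rho\leq1$, a general $k$-plane will do, as $k\leq g$. If $\rho=2$, take a plane on which $\varphi_1$ is injective and $\varphi_2=i\varphi_1$; there $\Delta=\omega_{11}^2$.

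\medskip\noindent{\bf Step 2:} The class $\chi=\pi_*([W]\cup[\Psi])\in H^{2k}(S,\R)$ is non-zero.

The boundary of the Satake compactification has codimension $g>k$. So a general $k$-dimensional linear section $C$ of it lies in $S$. By Bertini, $C$ is transversal to a resolution of $W$. Hence $\int_C\chi$ is the integral of $\Psi$ over the inverse image of $C$ in this resolution. Take $C$ close to a linear section tangent to the image of the plane found in Step 1. Then the integral is positive.

\medskip\noindent{\bf Step 3:} Restriction to products.

Choose $\Gamma'\subset Sp_{2n}(\Z)$ of finite index whose elements, extended by the identity, lie in $\Gamma$. Put $S'=\Gamma'\backslash\HH_n$. For fixed $\tau_1$, the locus $b=0$ gives a map $\iota:S'\to S$. By (I), $\chi$ is a non-zero polynomial in the odd $\lambda_i$. The class $\iota^*\chi$ is the same polynomial on $S'$. Since $2k<n$, it is non-zero by (I).

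Let $U=\bigwedge^{2\rho m}H^1(A^\rho,\R)$. Local flat sections of the associated local system on $S$ are forms with constant coefficients in the $dp^a_i$, $dq^a_i$. Multiplying them by $[W]\cup\xi^{\sigma m}$ and integrating along the fibres defines a class $w\in H^{2k}(S,U^*)$, with $\langle w,\Phi\rangle=\chi$. By (I), $w$ has coefficients in the $Sp$-invariant part of $U^*$.

Over $S'$ we have the flat section $\Omega=\bigwedge_a\bigwedge_{i\leq m}dp^a_i\wedge dq^a_i$. We claim that its projection to $U^{Sp}$ is a non-zero multiple of $\Phi$. By classical invariant theory, $U^{Sp}$ consists of polynomials in the $\omega_{aa'}$. For $\rho=2$, the form $\Omega$ is also invariant under $SL_2$ acting on the index $a$, and the invariants of a binary quadratic form are the polynomials in its discriminant. So in all cases the projection is a multiple of $\Phi$. It is non-zero because $\Omega\wedge\prod_a\omega_{aa}^n\neq0$. Therefore $\langle\iota^*w,\Omega\rangle$ is a non-zero multiple of $\iota^*\chi$.

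\medskip\noindent{\bf Step 4:} A compact cycle which meets $W$.

By Thom's theorem, there is a closed oriented $2k$-manifold $T$ with a smooth map to $S'$, such that $\int_T\iota^*\chi\neq0$. The non-simple $B_{\tau_2}$ form countably many subvarieties, each of real codimension at least $2n-2>2k$. By transversality we may assume that $T$ avoids them. The choice of $T$ does not depend on $\tau_1$.

Let $\cX_T$ be the pull-back of $\cX$ to $T$. Projection to the first $m$ coordinates defines a map $\cX_T\to A_1^\rho$, where $A_1$ is an abelian variety depending only on $\tau_1$. The form $\Omega$ is the pull-back of a volume form on $A_1^\rho$. Let $Z$ be the part of the fibre over $t_1$ on which $u_1=0$. The Poincar\'e dual of $Z$ is a non-zero multiple of $\Omega\wedge\xi^{\sigma m}$. Integration along fibres commutes with base change, so by Step 3 the class $[W]$ has non-zero value on $Z$. Hence the image of $Z$ meets $W$. Finally, $T$ is compact, so the points of $Z$ are represented by triples $(\tau_2,t_2,u_2)$ in a compact set independent of $(\tau_1,t_1)$.
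\end{proof}

\section{Equations on a simple abelian variety}

Let $B=B_{\tau_2}$ be simple of dimension $n$, with Riemann theta function $\vartheta$ and theta divisor $\Theta$. Call a function on $\C^n$ \emph{admissible} if it has one of the following forms, with $(\alpha,\beta)\neq(0,0)$:

(i) $\alpha\vartheta(z+x)+\beta\vartheta(z+y)$, where $x\neq y$ in $B$;

(ii) $\alpha\partial_u\vartheta(z+x)+\beta\vartheta(z+x)$, where $u\neq0$.

\noindent If $f(z)$ is admissible, so is $f(-z)$. The next lemma adapts the classical argument on sums of subvarieties of a simple abelian variety (see \cite[Chapter 8]{De}).

\begin{lemma}\label{sum}
Let $Y,Y'\subset\C^n$ be connected locally closed complex submanifolds. If an admissible function vanishes on $Y+Y'$, then $\dim Y+\dim Y'\leq n+1$.
\end{lemma}

\begin{proof}
We define an algebraic group $\cG$, which is an extension of $B$ by $\C^*$ or $\C$, and a divisor $V\subset\cG$. Let $l,l'$ run through $\Z^n$. In case (i), put
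$$\cG=(\C^n\times\C^*)/\{(l'+\tau_2l,\ \ex(l\cdot(y-x)))\},\quad V=\{\alpha\vartheta(z+x)+\beta w\,\vartheta(z+y)=0\}.$$
In case (ii), put
$$\cG=(\C^n\times\C)/\{(l'+\tau_2l,\ 2\pi i\,u\cdot l)\},\quad V=\{(\alpha\partial_u+\alpha w+\beta)\vartheta(z+x)=0\}.$$
Here $w$ is the last coordinate. The divisor $V$ is algebraic, since it extends to the $\p^1$-bundle which compactifies $\cG$. The zero set of our function is the inverse image of $V$ under the homomorphism $\C^n\to\cG$.

The map $V\to B$ is not surjective. This is clear if the function is a multiple of a translate of $\vartheta$. Otherwise, in case (i), the image misses the points lying on exactly one of $\Theta-x$ and $\Theta-y$. In case (ii), it misses the points of $\Theta-x$ where $\partial_u\vartheta(z+x)\neq0$.

Let $\bar Y,\bar Y'$ be the Zariski closures of the images of $Y,Y'$ in $\cG$. Let $Z\subset V$ be the closure of $\bar Y+\bar Y'$. Suppose $\dim Y+\dim Y'\geq n+2$. Then the fibre of $\bar Y\times\bar Y'\to Z$ through a general point, over $z\in Z$ say, has a component $F$ of dimension at least $2$ through that point. Regard $F$ as a subvariety of $\bar Y$, and identify all tangent spaces by translation. At a general $y\in F$ we have $T_yF\subset T_y\bar Y\subset T_zZ$. So the connected algebraic subgroup $H$ generated by $F-F$ has its Lie algebra inside $T_zZ$.

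As $\dim H\geq2$ and $B$ is simple, $H$ maps onto $B$. Since $\dim Z\leq n$, the group $H$ is isogenous to $B$ and $T_zZ={\rm Lie}\,H$. There is at most one such subgroup, because $\cG/H$ is affine. Thus $Z$ is a coset of $H$, and $V$ maps onto $B$. This is a contradiction.
\end{proof}

\begin{lemma}\label{graph}
Let $P,P'$ be disjoint sets with $|P|+|P'|\leq n$, and let $\mathcal E\subset P\times P'$. Take a variable $b_p\in\C^n$ for each $p\in P\cup P'$, and an admissible function $f_{pp'}$ for each $(p,p')\in\mathcal E$. Then every component of the set defined by
$$f_{pp'}(b_p+b_{p'})=0,\qquad(p,p')\in\mathcal E,$$
has codimension $|\mathcal E|$.
\end{lemma}

\begin{proof}
Take a minimal counterexample $\mathcal E$, a component $V$ of smaller codimension, and a pair $(p,p')\in\mathcal E$. By minimality, $V$ is also a component of the set defined by the other equations. Near a general point of $V$, these equations therefore imply $f_{pp'}(b_p+b_{p'})=0$.

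Fix all the variables except $b_p$ and $b_{p'}$ at such a point. None of the other equations involves both $b_p$ and $b_{p'}$. So they define a product $Y\times Y'$ of germs, with ${\rm codim}\,Y\leq|P'|-1$ and ${\rm codim}\,Y'\leq|P|-1$. Now $f_{pp'}$ vanishes on $Y+Y'$, and $\dim Y+\dim Y'\geq n+2$. This contradicts \ref{sum}.
\end{proof}

\section{Proof of \ref{dim}.}

Two elementary lemmas will provide the coordinates in which \ref{graph} applies.

\begin{lemma}\label{basis}
Let $j_1,\dots,j_m\in\Q^g/\Lambda$ with $m<g$. Let $M\subset\Q^g$ be the inverse image of the group $F$ which they generate. Then $M$ has a basis $e_1,\dots,e_g$ with $e_i\in j_i$ for $i\leq m$ and $e_i\in\Lambda$ for $i>m$.
\end{lemma}

\begin{proof}
Let $N$ kill $F$. A surjection of a finite free $\Z/N$-module onto $F$ is the sum of a projective cover and a zero map. So any two such surjections from modules of rank $g$ are isomorphic. Hence $M/NM$ has a basis lifting $(j_1,\dots,j_m,0,\dots,0)$. Multiplying the last vector by a unit, we can give it determinant $1$ with respect to a basis of $M$. It then lifts to a basis of $M$, since $SL_g(\Z)\to SL_g(\Z/N)$ is onto.
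\end{proof}

\begin{lemma}\label{cover}
For $1\leq N\leq d$ there are subsets $P,P'\subset G$ with $|P+P'|\geq N$ and $|P|+|P'|\leq3\sqrt N+1$.
\end{lemma}

\begin{proof}
We may assume $N>1$. Choose subgroups $H\subset K$ of $G$ with $K/H$ cyclic and $|H|<\sqrt N\leq|K|$. Let $P\subset K$ be a union of consecutive cosets of $H$, with $\sqrt N\leq|P|<2\sqrt N$. Each coset of $K$ is covered by one or more disjoint translates of $P$, followed by at most one further translate. Going through the cosets in turn, we cover $N$ elements with at most $2\lceil N/|P|\rceil-1$ translates. Finally, $|P|+2N/|P|\leq3\sqrt N$.
\end{proof}

Let $\cD\subset\cA^2$ be the closed set where the matrix $(\theta_j(x),\theta_j(y))_{j\in G}$ has rank at most $1$. Let $\cR\subset\cA\times_S\mathcal P$ be the corresponding set for $(\theta_j(x),\partial_u\theta_j(x))_{j\in G}$. The fibres of $\cD$, with the diagonal removed, are the sets $D$. The fibres of $\cR$ are the sets $R$.

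We raise the level of $\Gamma$ whenever needed, and use two normalisations. First, the period lattice is an orthogonal sum of $g$ planes. So $SL_2(\Z)^g$ acts on $\cA$, preserving $L$ up to translation by a torsion section. By this action, any one torsion section can be made \emph{real}, that is, given by a vector of $\Q^g$.

Second, we can translate $x$ and $y$ by a torsion section $\tau l$. By (\ref{shift}), this replaces the index set $G$ by a coset $J\subset\Q^g/\Lambda$ of $G$, which may be any coset. Put $J^\circ=\{j\in J:2j\neq0\}$. Its complement in $J$ has $0$ or $2^s$ elements, so $|J^\circ|\geq2h$.

\begin{lemma}\label{torsion}
Suppose $g\geq3$, $h\geq2$ and $d>2^{s+1}$. Then $\cD$ contains no pair of distinct torsion sections.
\end{lemma}

\begin{proof}
Let $(x,y)$ be such a pair. We may assume that $\eta=y-x$ is real, and then that $x$ is real, for a suitable $J$. Take $j,j'\in J^\circ$ with $j\neq\pm j'$. Take any basis as in \ref{basis} for these two classes. Let $\tau=irQ$, where $Q$ makes the basis orthonormal. The unique shortest vectors in $j$ and $j'$ are $e_1$ and $e_2$. Letting $r\to\infty$ in
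$$\theta_j(x)\theta_{j'}(y)=\theta_{j'}(x)\theta_j(y),$$
we obtain $(e_1-e_2)\cdot\eta\in\Z$.

Replacing $e_1$ by $e_1+e_i$ shows that $e_i\cdot\eta\in\Z$ for $i\geq3$. We may also add to $e_3$ any element of $\Lambda\cap(\Z e_1+\Z e_2)$. Hence $\Lambda\cdot\eta\subset\Z$. So $j\mapsto\ex(j\cdot\eta)$ is well defined on $J$. It takes equal values at $j$ and $j'$ whenever $j,j'\in J^\circ$ and $j\neq\pm j'$, so it is constant on $J^\circ$. As $\eta\notin\Z^g$, its level sets have at most $d/2$ elements. But $|J^\circ|\geq d-2^s>d/2$.
\end{proof}

\begin{pro}\label{upper}
Let $g\geq500$. Every component of $\cR$ which dominates $S$ has relative dimension at most $\kappa-1$. Every component of $\cD$ which dominates $S$ has relative dimension at most $\kappa$, unless it is the diagonal or a pair of torsion sections.
\end{pro}

\begin{proof}
Suppose that a component $W$ violates its bound. We first identify $W$ with a free subvariety of one of the spaces $\cX$, and denote by $c$ its codimension there.

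\medskip\noindent{\bf Case 1:} $W\subset\cD$, with $x$ and $y$ independent over $\Z$.

Take $(\rho,\sigma)=(2,0)$ and $t=(x,y)$.

\medskip\noindent{\bf Case 2:} $W\subset\cR$, with $x$ not torsion.

Take $(\rho,\sigma)=(1,1)$ and $t=x$.

\medskip\noindent{\bf Case 3:} $W\subset\cR$, with $x$ a torsion section.

Take $(\rho,\sigma)=(0,1)$, and choose $J$ so that $x$ is real.

\medskip
Otherwise $W\subset\cD$ lies in a torsion translate of $\{(at,a't)\}\simeq\cA$, where $a,a'$ are coprime integers and $t$ is not torsion on $W$. We then take $(\rho,\sigma)=(1,0)$. After our normalisations, and possibly exchanging $x$ and $y$, there are three possibilities.

\medskip\noindent{\bf Case 4:} $x=at+\gamma$ and $y=a't+\gamma$, with $a\neq a'$, $a\neq0$ and $\gamma\in\Q^g$.

\medskip\noindent{\bf Case 5:} $x=t$ and $y=t+\eta$, with $\eta\in\Q^g$ and $\Lambda\cdot\eta\not\subset\Z$.

\medskip\noindent{\bf Case 6:} $x=t$ and $y=t+\eta$, with $\eta\in\Q^g\setminus\Z^g$ and $\Lambda\cdot\eta\subset\Z$.

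\medskip
In Cases 1, 2 and 6 we are free to choose $J$, and we take $J\neq-J$. In Case 6 we have $\theta_j(y)=\ex(j\cdot\eta)\theta_j(x)$. So at each point of $W$, the $j$ with $\theta_j(x)\neq0$ lie in one level set of $\ex(j\cdot\eta)$. Since $W$ is irreducible, there is then a set $J'\subset J$ with $|J'|\geq d/2$, such that $\theta_j(x)$ vanishes on $W$ for all $j\in J'$.

The assumption on $\dim W$ gives
$$c\leq\min(d-2,\,2g)\ \text{ in Cases 1, 2},\qquad c\leq\min(h-1,\,g)\ \text{ in Cases 3--6}.$$

\medskip\noindent{\bf Step 1:} Choice of equations.

We choose $P\subset J$, $P'\subset G$, a set $X\subset P+P'$ and an element $j_0\in J$, such that
$$|X|=c+1,\qquad X\cap(-X)=\emptyset,\qquad j_0\notin X\cup(-X).$$
In Case 6 we also require $X\subset J'$.

In Cases 1 and 2, apply \ref{cover} with $N=c+1$ and translate $P$ into $J$. The element $j_0$ exists because $c+1<d$ and $J\neq-J$.

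In Cases 3--6, apply \ref{cover} with $N=\min(d,4g+4)$. Here $h\geq1$, so $|J^\circ|\geq2h\geq d/2$. In Cases 3--5, averaging over the translates of $P$ in $J$ gives one for which
$$|(P+P')\cap J^\circ|\ \geq\ N|J^\circ|/d\ \geq\ \min(2h,2g+2)\ \geq\ 2(c+1).$$
We take $X$ inside this set. In Case 6, the same averaging gives $|(P+P')\cap J'|\geq c+1$, which suffices since $J\neq-J$. In these four cases $j_0$ exists because $2(c+1)\leq2h<d$.

Put $m=|P|+|P'|+1$, $n=g-m$ and $k=(\rho+\sigma)m$. For $g\geq500$ we have
\begin{equation}\label{range}
\begin{aligned}
2k+m&=5m\leq15\sqrt{2g+1}+10<g&&\text{in Cases 1, 2},\\
2k+m&=3m\leq18\sqrt{g+1}+6<g&&\text{in Cases 3--6}.
\end{aligned}
\end{equation}
Thus $2k<n$, and the numerical hypotheses of \ref{meet} and \ref{graph} hold.

\medskip\noindent{\bf Step 2:} Choice of coordinates.

Regard $P$ and $P'$ as disjoint index sets, and apply \ref{basis} to $j_0$ and their elements. The resulting basis of $M$ consists of a vector $e_0\in j_0$, vectors $e_p\in p$ for $p\in P\sqcup P'$, and $n$ vectors of $\Lambda$. We use it to write $M=\Z^m\oplus\Z^n$, and take the corresponding coordinates for $z$ and $\tau$. In Case 5 we arrange that $\eta_2\notin\Z^n$, by adding an element of $\Lambda\cap\Z^m$ to the last basis vector if necessary.

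With $\vartheta$ the theta function of $B_{\tau_2}$, we have for $j\in M/\Lambda$
\begin{equation}\label{expand}
\theta_j(z)=\sum_{\nu\in j\cap\Z^m}\ex(\tau_1[\nu]/2+\nu\cdot z_1)\,\vartheta(z_2+b\nu).
\end{equation}
Write $b_0=be_0$ and $b_p=be_p$ for the columns of $b$.

For $\nu\in\Z^m$ put $l=\sum_{p\in P}\nu_p$ and $l'=\sum_{p\in P'}\nu_p$. For small $\varepsilon>0$, consider the positive definite form
$$2\nu_0^2+\sum_{p\in P\sqcup P'}\nu_p^2+2(l-l')^2-\varepsilon(2\nu_0^2+l^2).$$
Its value is $2-2\varepsilon$ at $\pm e_0$, and $2-\varepsilon$ at $\pm(e_p+e_{p'})$ for $p\in P$, $p'\in P'$. At all other non-zero vectors its value is at least $2$. Let $Q$ be a small generic perturbation of this form.

Each $j\in X$ contains a vector $e_p+e_{p'}$. It contains none of $0,\pm e_0$, and no two opposite vectors. So $j\cap\Z^m$ has a unique $Q$-shortest vector $\nu_j$, of the form $\pm(e_p+e_{p'})$. Distinct $j\in X$ give distinct pairs $(p,p')$. The set $N_0$ of shortest vectors in $j_0\cap\Z^m$ is $\{0\}$, $\{e_0\}$ or $\{\pm e_0\}$.

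\medskip\noindent{\bf Step 3:} Passage to the limit.

Fix a general real value of $t_1$. Set $u_1=0$ and $\tau_1=irQ$ with $r>0$. The remaining variables are $b$ and $(\tau_2,t_2,u_2)$. In Cases 1--5 we add a variable $(\alpha:\beta)\in\p^1$, and express the rank condition as
$$\alpha\theta_j(x)+\beta\theta_j(y)=0\qquad\text{or}\qquad(\alpha\partial_u+\beta)\theta_j(x)=0,\qquad j\in X\cup\{j_0\}.$$
In Case 6 we use the equations $\theta_j(x)=0$, $j\in X$. Let $v$ denote all the variables other than $b$; for the projective ones we work in affine charts.

By (\ref{expand}), the equations read
$$\sum_{\nu\in j\cap\Z^m}e^{-\pi rQ[\nu]}f_\nu(b\nu)=0,$$
where
$$f_\nu(z)=\begin{cases}
\alpha\,\ex(\nu\cdot x_1)\vartheta(z+x_2)+\beta\,\ex(\nu\cdot y_1)\vartheta(z+y_2)&\text{in Cases 1, 4, 5},\\
\ex(\nu\cdot x_1)(\alpha\partial_{u_2}+\beta)\vartheta(z+x_2)&\text{in Cases 2, 3},\\
\ex(\nu\cdot x_1)\vartheta(z+x_2)&\text{in Case 6}.
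\end{cases}$$
On a compact set of $(v,b)$ we have $|f_\nu(b\nu)|\leq Ce^{C|\nu|^2}$ for some $C$. Divide each equation by its largest factor $e^{-\pi rQ[\nu]}$. As $r\to\infty$, the equations then converge locally uniformly to
\begin{equation}\label{limit}
f_{\nu_j}(b\nu_j)=0\quad(j\in X),\qquad F(v,b_0):=\sum_{\nu\in N_0}f_\nu(b\nu)=0.
\end{equation}
The last equation is absent in Case 6. Let $V$ be the zero set of (\ref{limit}). Put $c'=c+1$ in Cases 1--5, and $c'=c$ in Case 6.

By \ref{meet}, for each $r$ the inverse image of $W$ meets our slice at a point with $b=0$ and $(\tau_2,t_2,u_2)\in\mathcal K$. The intersection has codimension at most $c$ in the slice at that point. In Cases 1--5, above each of its points there is a solution $(\alpha:\beta)$, and $\p^1$ is compact. So in all cases the system for $r$ has a solution $(v_r,0)$ over this point, at which its zero set has codimension at most $c'$.

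Along a sequence $r\to\infty$, the $v_r$ converge to a point $v_\infty$ with $B_{\tau_2}$ simple. Local dimension is upper semicontinuous under locally uniform convergence of the equations. Indeed, a projection which makes $V$ proper and finite over a small polydisc does the same for the nearby systems. Hence $(v_\infty,0)\in V$ and
\begin{equation}\label{small}
{\rm codim}_{(v_\infty,0)}V\leq c'.
\end{equation}

\medskip\noindent{\bf Step 4:} The contradiction.

In Case 6 all the $f_{\nu_j}$ are admissible at $v_\infty$. So \ref{graph} gives codimension at least $|X|=c+1$, contradicting (\ref{small}).

In the other cases we first check that $F$ is not identically zero. In Cases 1, 4 and 5 this holds even for fixed $\tau_2$: put $\beta=0$, and note that $x_2+b_0$ and $x_2-b_0$ vary independently. In Cases 2 and 3 with $|N_0|=1$, put $\alpha=0$ and $b_0=0$, and use that $\vartheta(x_2)\to1$ as ${\rm Im}\,\tau_2\to\infty$, for real $x_2$. In Cases 2 and 3 with $N_0=\{\pm e_0\}$, write $F=\alpha F_1+\beta F_2$. Differentiating in $b_0$, we find
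$$F_1+\partial_{u_2}F_2=2\,\ex(e_0\cdot x_1)\,\partial_{u_2}\vartheta(x_2+b_0)\not\equiv0.$$

In Cases 1 and 4, let $\Sigma$ be the set of $v$ with $x_2=y_2$ in $B_{\tau_2}$. In Cases 2, 3 and 5, let $\Sigma$ be empty. If $v\notin\Sigma$ and $B_{\tau_2}$ is simple, all the $f_\nu$ are admissible; in Case 5 this uses $\eta_2\notin\Z^n$.

a) Suppose $v_\infty\notin\Sigma$. The projection $(v,b)\mapsto(v,b_0)$ maps $V$ into the hypersurface $F=0$. By \ref{graph}, the fibre of $V$ through $(v_\infty,0)$ has codimension $c+1$ in the space of the $b_p$. So $V$ has codimension at least $c+2$ at this point, contradicting (\ref{small}).

b) Suppose $v_\infty\in\Sigma$. Fix $\tau_2$ at its value at $v_\infty$; inequality (\ref{small}) remains true in this slice. By the argument of a), the part of $V$ off $\Sigma$ has codimension at least $c+2$. Near $v_\infty$, the set $\Sigma$ has codimension $n$, and $y_2-x_2$ is a fixed period on it. So on $\Sigma$ we have
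$$f_\nu(z)=\vartheta(z+x_2)\,\big(\alpha\,\ex(\nu\cdot x_1)+\beta\,\ex(\nu\cdot y_1)\,\psi(z+x_2)\big),$$
where $\psi$ is a nowhere vanishing factor of automorphy.

As $t_1$ is general, the numbers $\ex(\nu_j\cdot(y_1-x_1))$, $j\in X$, are distinct. So the bracket vanishes at $(v_\infty,z=0)$ for at most one $\nu_j$. On $\Sigma$, near $(v_\infty,0)$, the equations for the other $j\in X$ become $\vartheta(b\nu_j+x_2)=0$. By \ref{graph}, the part of $V$ over $\Sigma$ has codimension at least $n+c\geq c+2$. This again contradicts (\ref{small}).
\end{proof}

\begin{proof}[Proof of \ref{dim}]
By \ref{upper}, we have $\dim R\leq\kappa-1$. Also $\dim D\leq\kappa$ if $\kappa\geq0$, and $D$ is finite if $\kappa<0$.

Suppose $\kappa<0$. Then $h\geq g+1$, so the integer $d/2^s$ is at least $2$. If it exceeds $2$, then $D$ is empty by \ref{torsion} and \ref{upper}. If it equals $2$, then $\delta$ is exceptional or $\delta=(2,\dots,2,4)$. In the first case $D$ is non-empty, by Case 3 of Section 2. In the second, $L$ is the square of a generic bundle of type $(1,\dots,1,2)$, which has no fixed divisor. So $L$ is very ample by Ohbuchi's theorem \cite{O}.

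Suppose $\kappa\geq0$, so that $h\leq g$. If $h=g$, then $\kappa=0$ and $R$ is empty, so $D$ is non-empty by \ref{nec}.

If $h<g$, the odd sections have a common zero set of dimension at least $g-h$. Each of its points $x$ with $2x\neq0$ gives $(x,-x)\in D$. The directions at $0$ killed by the differentials of the odd sections form a subset of $R$ of dimension at least $g-1-h$. In particular $D$ and $R$ are non-empty. Each is the locus where a $2\times d$ matrix has rank at most $1$, so each has codimension at most $d-1$. Hence also $\dim D\geq2g+1-d$ and $\dim R\geq2g-d$. This gives $\dim D\geq\kappa$ and $\dim R\geq\kappa-1$.
\end{proof}

\begin{remark}
The bound $g\geq500$ is used only in (\ref{range}), and we have not optimised it. Some lower bound is inherent in the method, since \ref{meet} depends on the stable range in (I).
\end{remark}

\end{document}
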